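\documentclass[a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{df}[prop]{Definition}

\newenvironment{thn}[1]{\vskip 0.2cm \noindent{\bf Theorem #1.} \it}{\rm
\vspace{0.2cm}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Global rigidity of non-convex inscribed polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A polyhedron in $\R^3$ is decomposable if the domain it bounds can be
triangulated with no new vertex. We prove Cauchy's theorem, with no
convexity assumption, for decomposable polyhedra inscribed in spheres:
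two of them with the same combinatorics and the same edge lengths are
congruent. The triangulations of the two interiors may be unrelated.
We also prove that decomposable ideal or hyperideal hyperbolic polyhedra
are determined by their edge lengths, and by their dihedral angles. This
extends the uniqueness theorems of Rivin and of Bao and Bonahon to
non-convex polyhedra. These results follow from a sharp inequality
between volumes, which we obtain from an integral of quantum dilogarithms
depending only on the boundary.

\bigskip

\begin{center} {\bf R{\'e}sum{\'e}} \end{center}

Nous montrons que deux poly{\`e}dres inscrits dans des sph{\`e}res,
triangulables sans nouveau sommet, de m{\^e}me combinatoire et de
m{\^e}mes longueurs d'ar{\^e}tes, sont congruents, m{\^e}me s'ils ne sont
pas convexes. De m{\^e}me, un poly{\`e}dre hyperbolique id{\'e}al ou
hyperid{\'e}al d{\'e}composable est d{\'e}termin{\'e} par ses longueurs
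d'ar{\^e}tes, et aussi par ses angles di{\`e}dres. Ces {\'e}nonc{\'e}s
d{\'e}coulent d'une in{\'e}galit{\'e} optimale entre volumes.
\end{abstract}

\bigskip

This paper is about the uniqueness of non-convex polyhedra with given
edge lengths, or with given dihedral angles. We use the following
terminology.

\begin{df}
A {\bf polyhedron} is an embedding in $\R^3$ of a simplicial 2-sphere
$S$ which is affine on each simplex. It is {\bf decomposable} if the
compact domain it bounds is the support of a geometric simplicial complex
which has boundary $S$ and no other vertex.
\end{df}

Two polyhedra have the {\bf same combinatorics} if they are embeddings of
the same $S$. They are {\bf congruent} if the embeddings differ by an
isometry.

By Cauchy's theorem \cite{cauchy}, two convex polyhedra with the same
combinatorics and the same edge lengths are congruent. Without convexity
this is false even locally \cite{connelly}. Cauchy's argument applies to
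some classes of non-convex polyhedra \cite{stoker,RR}, and there are
uniqueness results when both the lengths and the angles are prescribed
\cite{CK}. Schlenker \cite{rcnp} found a criterion of another kind: a
decomposable polyhedron with its vertices on an ellipsoid is
{\it infinitesimally} rigid. This led to further infinitesimal results for
polyhedra with vertices in convex position \cite{CS,IS}. Our first result
is the global counterpart of this criterion, for spheres.

\begin{thn}{A}
Let $P$ and $P'$ be decomposable polyhedra, each with its vertices on a
sphere. If they have the same combinatorics and the same edge lengths,
then they are congruent.
\end{thn}

The two spheres are not assumed to have the same radius, and the two
decompositions are not assumed to be related in any way.

Decomposability cannot be dropped, as Wunderlich's twisted octahedra
\cite{wunderlich} show. Take two horizontal equilateral triangles
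inscribed in the unit vertical cylinder, at heights $0$ and $H$, and join
each lower vertex to two upper vertices, turned from it by the angles
$\varphi\pm\pi/3$, where $\pi/3<\varphi<2\pi/3$. This octahedron is embedded
and inscribed in a sphere, and its edge lengths do not change when
$(\varphi,H^2)$ is replaced by $(\pi-\varphi,H^2-2\cos\varphi)$.

Theorem A comes from hyperbolic geometry. In the projective model, where
$H^3$ is an open ball of $\R^3$, a simplex is {\bf ideal} if its vertices
are on the boundary sphere. It is {\bf hyperideal} if its vertices are
outside the closed ball while its edges meet the open ball. A hyperideal
simplex is truncated by the planes dual to its vertices, and its volume
and edge lengths are measured after truncation. For an ideal simplex we
choose a horosphere at each vertex, and the length of an edge is the
signed distance between the horospheres at its ends.

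\begin{df}
A {\bf decomposable ideal} (resp. {\bf hyperideal}) {\bf polyhedron} is a
polyhedron with a decomposition in which all simplices are ideal (resp.
hyperideal). Its volume $V(P)$ is the sum of the volumes of the simplices.
We denote by $l_e(P)$ the hyperbolic length of an edge $e$, and by
$\theta_e(P)\in(0,2\pi)$ the interior hyperbolic dihedral angle at $e$.
\end{df}

In the next three statements, $P$ and $P'$ are decomposable polyhedra with
the same combinatorics, either both ideal or both hyperideal. Congruence
refers to the isometries of $H^3$.

\begin{thn}{B}
If $P$ and $P'$ have the same edge lengths (for some choice of
horospheres, in the ideal case), then they are congruent.
\end{thn}

\begin{thn}{C}
If $P$ and $P'$ have the same dihedral angles, then they are congruent.
\end{thn}

For convex polyhedra, theorem C is due to Rivin \cite{rivin} in the ideal
case and to Bao and Bonahon \cite{BB} in the hyperideal case. The
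infinitesimal versions of theorems B and C, for hyperideal polyhedra, are
in \cite{rcnp}. Theorem B can also be read as a statement on circles in
$S^2$, since $\cosh l_e$ is the inversive distance between the circles
dual to the ends of $e$. Circle configurations with given inversive
distances are not unique in general \cite{MS}, and the known global
uniqueness theorems on the sphere assume convexity \cite{BBP,BBL}.

Both theorems follow from one inequality.

\begin{thn}{D}
We have
$$ V(P')\leq V(P)-\frac12\sum_e l_e(P)\big(\theta_e(P')-\theta_e(P)\big)~, $$
where the sum is over the edges of $P$. Equality holds only if $P$ and
$P'$ are congruent.
\end{thn}

So, on the set of all decomposable ideal (or hyperideal) polyhedra with
given combinatorics, the volume is the restriction of a single concave
function of the dihedral angles, namely the infimum over $P$ of the
right-hand side.

When $P$ and $P'$ have decompositions with the same combinatorics,
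theorem D is obtained by adding up the concavity inequalities for the
simplices; this is the variational method of
\cite{rivin,hphm,rcnp,LY}. Two convex polyhedra are always in this
situation, since both are cones from any one of their vertices. For
non-convex polyhedra the method stops there: the simplices of a
decomposition of $P'$, drawn on the vertices of $P$, may be turned inside
out.

To compare two decompositions, we replace the extremum over the lengths
of the interior edges by an integral $Z_T$, which depends on a parameter
$h>0$ and gives back the extremum when $h\to0$. These integrals are not
new. They are versions with boundary of the state integrals of Kashaev,
Luo and Vartanov \cite{KLV} in the ideal case, and of Liu, Ming, Sun, Wu
and Yang \cite{LMSWY} in the hyperideal case. Ben Aribi and Wong
\cite{BW} observed, in connection with Casson's conjecture on cusped
manifolds, that the decay rate of such an integral bounds the volumes of
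angle structures. The difficulty is that we only control $Z_T$ for
triangulations with an angle structure, and this property is lost along a
general sequence of Pachner moves. Our main step, proposition
\ref{pr:invariance}, is that for balls $Z_T$ nevertheless depends only on
the boundary. It rests on the two elementary lemmas of section 2.

The polyhedra need only be immersed: the proofs use nothing more than a
simplicial ball with angle $2\pi$ around each interior edge. On the other
hand, we do not know whether theorem A holds for ellipsoids. The
projective invariance used in \cite{rcnp} concerns only first-order
deformations.

\section{Angle structures on balls}

This section collects the properties of simplices which we need; see
\cite{rivin,BB,rcnp,LY} for proofs. The ideal and hyperideal cases are
treated together. We set $\cL=\R$ in the first and $\cL=(0,\infty)$ in
the second, and $|\cdot|$ is the $\ell^1$ norm.

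The {\bf shape} of a simplex is the vector $\theta\in(0,\pi)^6$ of its
dihedral angles. The ideal shapes are the vectors whose sum at each vertex
is $\pi$. Opposite angles are then equal, so these shapes form an open
triangle. The hyperideal shapes are the vectors whose sum at each vertex
is less than $\pi$. In both cases the volume $V(\theta)$ is smooth, its
Hessian is negative definite, and it satisfies the Schl\"afli formula
\begin{equation} \label{eq:schlafli}
dV=-\frac12\, l\cdot d\theta~,
\end{equation}
where $l\in\cL^6$ is the vector of edge lengths.

We call a function on the edges of a complex {\bf trivial} if it has the
form $l_{ij}=a_i+a_j$ in the ideal case, and if it is zero in the
hyperideal case. Adding a trivial function amounts to changing the
horospheres. On a simplex, the trivial functions are exactly those which
are orthogonal to all variations of the shape.

The length vectors of simplices form an open subset $\Omega$ of $\cL^6$,
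on which the shape is a smooth function of $l$. We set
$\cov(l)=V(\theta)+\frac12\theta\cdot l$. By (\ref{eq:schlafli}) and the
concavity of $V$, the gradient of $\cov$ is $\theta/2$, and its Hessian is
positive semi-definite, with kernel the trivial functions.

\begin{df}
A {\bf ball} is a simplicial complex $T$, homeomorphic to the closed
3-ball, with no interior vertex. An {\bf angle structure} $\theta$ on $T$
is a choice of a shape $\theta_t$ for each simplex $t$, such that the
angles around each interior edge add up to $2\pi$. It is {\bf geometric}
if some function on the edges of $T$ restricts, on each $t$, to a length
vector of shape $\theta_t$.
\end{df}

A decomposition of an ideal or hyperideal polyhedron is a ball with a
geometric angle structure. Given an angle structure $\theta$ and a
function $l$ on the boundary edges, we write $\theta_e$ for the total
angle at a boundary edge $e$, and
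$$ H(\theta,l)=\sum_t V(\theta_t)+\frac12\sum_{e\subset\partial T}\theta_el_e~. $$

\begin{lemma} \label{lm:trivial}
A function on the edges of a ball which is trivial on each simplex is
trivial. If it also vanishes on the boundary, it is zero. Consequently
the linear map which sends variations of the shapes to the variations of
the angle sums at the interior edges is onto.
\end{lemma}

\begin{proof}
Only the ideal case needs an argument. The number
$a_i=(l_{ij}+l_{ik}-l_{jk})/2$ can be read on any triangle containing
$i$. Since the link of $i$ is a disk, it is the same for all simplices
containing $i$. Each vertex is in a boundary triangle, which gives the
second assertion. The third is the dual form of the second.
\end{proof}

\begin{lemma} \label{lm:local}
Let $\theta$ be a geometric angle structure on $T$, with boundary lengths
$l$. Each $\tilde l$ close to $l$ gives the boundary lengths of a
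geometric angle structure $\theta(\tilde l)$, which depends smoothly on
$\tilde l$, with $\theta(l)=\theta$. The gradient of
$\tilde l\mapsto H(\theta(\tilde l),\tilde l)$ at $l$ is $(\theta_e/2)_e$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the vector of the interior edge lengths, and let
\begin{equation} \label{eq:Phi}
\Phi(l,\lambda)=\sum_t\cov\big((l,\lambda)_{|t}\big)-\pi\sum_e\lambda_e~.
\end{equation}
The critical points in $\lambda$ are the geometric angle structures, and
$\Phi=H$ at those points. By lemma \ref{lm:trivial}, the Hessian in
$\lambda$ is positive definite. The result follows from the implicit
function theorem, since $\partial\Phi/\partial l_e=\theta_e/2$.
\end{proof}

\section{Cuts and cones}

We show here that a ball with an angle structure can be taken apart one
triangle at a time, and that the cones over a sphere are connected through
balls with angle structures.

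\begin{lemma} \label{lm:cut}
Let $T$ be a ball with an angle structure and at least two simplices.
Then some interior triangle of $T$ has at least two edges on the boundary.
\end{lemma}

\begin{proof}
Suppose not. For a simplex $t$, let $f_t$ be the number of its faces which
are interior in $T$, and let $\alpha_t$ be the sum of its angles at the
interior edges of $T$. Since there is no interior vertex,
$$ \sum_t\Big(1-\frac{f_t}{2}+\frac{\alpha_t}{2\pi}\Big)
=\#\{\mbox{simplices}\}-\#\{\mbox{interior triangles}\}
+\#\{\mbox{interior edges}\}=\chi(\partial T)-\chi(T)=1~. $$
If $t$ had two boundary faces, each of its other faces would have two
boundary edges, and so would be a boundary face; then $T=t$, which is
excluded. If $t$ has one boundary face, then $f_t=3$ and the interior
edges of $t$ have a common vertex, so $\alpha_t\leq\pi$. If it has none,
then $f_t=4$ and $\alpha_t\leq2\pi$. So no term of the sum is positive, a
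contradiction.
\end{proof}

Let $vwx$ be such a triangle, with $xv$ and $xw$ on the boundary. We
{\bf cut} $T$ along it. There are two cases.

\begin{itemize}
\item The edge $vw$ is on the boundary. The triangle is then a properly
embedded disk, and it separates $T$ into two balls $T_1$ and $T_2$.
\item The edge $vw$ is interior. It is a chord of the link of $x$, and
divides this link into two disks. We replace $x$ by two vertices $x_1,x_2$,
one joined to each disk, and obtain a simplicial complex $T^\circ$. It is
again a ball, because $T$ has been slit along a disk which meets
$\partial T$ in an arc of its own boundary. The edge $vw$ and the
triangles $vwx_1$, $vwx_2$ are on $\partial T^\circ$.
\end{itemize}
In both cases the new balls inherit an angle structure, and they have
fewer interior triangles than $T$. (So $T$ is locally constructible in the
sense of \cite{DJ}.)

Let now $S$ be a simplicial 2-sphere and $v$ one of its vertices. The
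{\bf cone} $C_v(S)$ is obtained by joining $v$ to the triangles of $S$
which do not contain it. It is a ball with boundary $S$, and its interior
edges join $v$ to the vertices not adjacent to it in $S$. Recall that a
{\bf 2--3 move} replaces two simplices with a common face by three
simplices around the edge joining their opposite vertices.

\begin{lemma} \label{lm:cones}
Let $vw$ be an edge of $S$. There is a sequence of 2--3 and 3--2 moves
from $C_v(S)$ to $C_w(S)$ in which every ball has an ideal angle structure
and a hyperideal angle structure.
\end{lemma}

\begin{proof}
By Steinitz's theorem, $S$ is the boundary of a convex polytope. Central
projection from $v$ draws the triangles not containing $v$ as a
triangulation of a convex polygon, with $w$ as a corner. By a projective
map, send to infinity a line which meets this polygon only at $w$, with
$w$ going to the upward vertical direction. The triangles containing $w$
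become vertical half-strips. The others fill a region $D$ bounded by two
edge paths, $\Gamma_+$ above and $\Gamma_-$ below, which have the same
endpoints and are graphs over the horizontal axis. After a small
perturbation, no bounded edge is vertical.

Let $\Gamma$ be an edge path with the same endpoints which is also a graph.
We define $T_\Gamma$ by joining $v$ to the triangles of $D$ below
$\Gamma$, joining $w$ to those above $\Gamma$, and joining the edge $vw$
to the edges of $\Gamma$. Then $T_{\Gamma_+}=C_v(S)$ and
$T_{\Gamma_-}=C_w(S)$.

If $\Gamma\neq\Gamma_-$, some triangle below $\Gamma$ has its whole upper
boundary in $\Gamma$. Indeed, take an edge of $\Gamma$ with a triangle
below it. If this triangle does not extend horizontally beyond the edge,
we are done. Otherwise it extends, say, beyond the right endpoint $q$. It
then contains the points just below $q$, so the next edge of $\Gamma$ also
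has a triangle below it. If the second triangle extends to the left of
$q$, it equals the first one, and we are done. If not, we repeat the
argument with the second triangle. This must stop, since we move to the
right.

We can thus go from $\Gamma_+$ to $\Gamma_-$ by pushing $\Gamma$ down
across one triangle at a time. If the triangle is $pqr$, with upper
boundary $pq$, then $vwpq$ and $vpqr$ are replaced by $wpqr$, $vwpr$ and
$vwrq$. This is a 2--3 move. If the upper boundary has two edges, we get
in the same way a 3--2 move.

To find the angle structures, consider the plane as part of
$\partial H^3=\C\cup\{\infty\}$. Put $v$ at $\infty$ and $w$ at $iR$, with
$R$ large. Orient the simplices of $T_\Gamma$ as $[v,p,q,r]$ or
$[w,p,q,r]$ when $pqr$ is counterclockwise, and as $[v,p,q,w]$ when $p$ is
to the left of $q$. These orientations are coherent. For $R$ large all the
corresponding ideal simplices are non-degenerate and have the same
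orientation in $H^3$, because the triangles $pqw$ are counterclockwise and
because $w\to v$ in $\partial H^3$.

The angle sum at each interior edge is therefore a positive multiple of
$2\pi$. In $C_v(S)$ it is $2\pi$, as we see on the planar drawing by
letting $R\to\infty$. This persists under the moves. Indeed the sum at the
central edge of a move has three terms, all in $(0,\pi)$. At each of the
nine other edges, one angle in $(0,\pi)$ is exchanged with a sum of two
such angles which is equal to it modulo $2\pi$, and hence equal to it.

Finally, pass to the projective model and shrink the ball slightly,
keeping the vertices fixed. All the simplices become hyperideal. The angle
sums are still multiples of $2\pi$, so by continuity they are still $2\pi$.
\end{proof}

\section{Weights of simplices}

We now attach to each simplex a function of its edge lengths. It satisfies
an exact identity for the 2--3 move, and behaves like $e^{-\cov/h}$ when
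$h\to0$.

\begin{prop} \label{pr:weights}
In each of the two cases there are, for small $h>0$, a continuous function
$F_h:\cL^6\to\R$, invariant under the permutations of the four vertices,
and a continuous function $m_h:\cL\to(0,\infty)$, with the following
properties.
\begin{enumerate}
\item Consider a 2--3 move replacing $t_1,t_2$ by $t'_1,t'_2,t'_3$. For
any lengths in $\cL$ on the nine edges of $t_1\cup t_2$,
$$ F_h(t_1)F_h(t_2)=\int_\cL F_h(t'_1)F_h(t'_2)F_h(t'_3)\,m_h(s)\,ds~, $$
where $s$ is the length of the new edge.
\item For each compact set $K$ of shapes there is a constant $C$ such
that, for $h$ small, for all $\theta\in K$ and all $l\in\cL^6$,
$$ |F_h(l)|\leq h^{-C}\exp\Big(-\frac{V(\theta)+\frac12\theta\cdot l}{h}
+C|l|\Big)~. $$
Moreover $m_h(s)\leq\exp(\pi s/h+|s|)$.
\item When $h\to0$, $h\log|F_h|\to-\cov$ locally uniformly on $\Omega$,
and $h\log m_h(s)\to\pi s$ locally uniformly on $\cL$.
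\end{enumerate}
\end{prop}

The proof takes the rest of this section. Set $Q=\pi+h$. The hyperbolic
gamma function with periods $\pi$ and $h$, a form of Faddeev's quantum
dilogarithm, is given for $0<\re x<Q$ by
$$ \log\gamma(x)=\int_0^\infty\Big(\frac{\sinh((Q-2x)u)}
{2\sinh(\pi u)\sinh(hu)}-\frac{Q-2x}{2\pi hu}\Big)\frac{du}{u}~. $$
It satisfies $\gamma(x)\gamma(Q-x)=1$ and
$\gamma(x+h)=2\sin(x)\gamma(x)$. Let
$\Lambda(z)=-\int_{\pi/2}^z\log(2\sin u)\,du$ be the Lobachevsky function,
which is holomorphic for $0<\re z<\pi$. For $\re z$ in a compact subset of
$(0,\pi)$ and $r\in[0,1]$,
\begin{equation} \label{eq:gamma}
\log\gamma(z+rh)=-\frac{\Lambda(z)}{h}+\Big(r-\frac12\Big)\log(2\sin z)
+O\big(h(1+|\im z|)\big)~.
\end{equation}
Indeed, for $r=1/2$, replace $\sinh(hu)$ by $hu$ in the integral. Since
$0\leq 1/u-1/\sinh u\leq u/6$, the error is $O(h(1+|\im z|))$. The new
integral has the form $f(z)/h$, with $f(\pi/2)=0$, and the functional
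equation gives $f'=\log(2\sin z)$. The other values of $r$ follow from
Taylor's formula. We also note that
\begin{equation} \label{eq:Lambda}
\frac{\partial}{\partial y}\re\Lambda(\alpha+iy)=\arg\sin(\alpha+iy)
=\arctan(\cot\alpha\tanh y)~.
\end{equation}
So $\re\Lambda(\alpha+iy)=(\pi/2-\alpha)|y|+O(1)$, and this function of
$y$ has positive second derivative when $\alpha<\pi/2$.

In both cases $F_h$ will be a contour integral. Given a shape $\theta$, we
will choose the contour so that, by (\ref{eq:gamma}),
\begin{equation} \label{eq:form}
|F_h(l)|=\Big|c_h\int_{\R^k}e^{-U(y,l)/h}\,a(y,l)\,
e^{O(h(1+|y|+|l|))}\,dy\Big|~.
\end{equation}
Here $c_h$ is a non-zero constant times a power of $h$, and $a$ is a
continuous, nowhere vanishing function with $|a|\leq e^{C(1+|y|+|l|)}$.
We will check the following properties, with constants which are locally
uniform in $\theta$.
\begin{enumerate}
\item[(i)] $\re U(y,l)\geq V(\theta)+\frac12\theta\cdot l$.
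\item[(ii)] $\re U(y,l)\geq c|y|-C(1+|l|)$, with $c>0$.
\item[(iii)] If $l\in\Omega$ has shape $\theta$, then equality holds in
(i) for exactly one $y$. This $y$ is a critical point of $U(\cdot,l)$, and
the Hessian of $\re U(\cdot,l)$ there is positive definite.
\end{enumerate}
They imply the statements on $F_h$ in points 2 and 3. For point 2, write
$U/h=(1/h-C')U+C'U$ with $C'$ a large constant, and apply (i) to the first
term and (ii) to the second. For point 3, take $\theta$ to be the shape of
$l$. Laplace's method shows that $|F_h(l)|$ is equivalent, locally
uniformly, to $|c_h|h^{k/2}e^{-\cov(l)/h}$ times a positive continuous
function of $l$. The statements on $m_h$ will be clear from its formula.

\paragraph{1st case: ideal simplices.}
We write a shape as a triple $(\theta_1,\theta_2,\theta_3)$, each entry
being carried by two opposite edges. The same convention applies to other
triples, and $x\cdot l$ is still a sum over six edges. Let
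$$ F_h(l)=c_h\int_{y_1+y_2+y_3=0}\gamma(x_1)\gamma(x_2)\gamma(x_3)\,
e^{-x\cdot l/2h}\,dy~,\quad x=\frac{Q}{\pi}\theta+iy~,
\qquad m_h(s)=e^{Qs/h}~, $$
with $c_h>0$ to be chosen. This is a Laplace transform of the weight used
in \cite{KLV}. It has the form (\ref{eq:form}), with
$$ U(y,l)=\sum_j\Lambda(\theta_j+iy_j)+\frac12(\theta+iy)\cdot l~. $$

Let $G(y)=\sum_j\re\Lambda(\theta_j+iy_j)$, so that $G(0)=V(\theta)$. Two
of the $y_j$ have the same sign, say $y_2$ and $y_3$, and then
$$ G(y)=\sum_j\Big(\frac\pi2-\theta_j\Big)|y_j|+O(1)
=\theta_3|y_2|+\theta_2|y_3|+O(1)~. $$
This proves (ii), and shows that $G$ has a minimum. By (\ref{eq:Lambda}),
at a critical point of $G$ the three numbers $s_j=\sin(\theta_j+iy_j)$ have
the same argument. The three complex angles add up to $\pi$, so
$\cos(\theta_1+iy_1)=(s_2^2+s_3^2-s_1^2)/(2s_2s_3)$, which is real. Hence
$y_1=0$, and likewise $y_2=y_3=0$. This proves (i), with equality only at
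$y=0$. The rest of (iii) follows from (\ref{eq:schlafli}) and from the
fact that the Hessian of $V$ is negative definite.

The integrand decays exponentially, so by Cauchy's integral theorem $F_h$
does not depend on $\theta$ (taken in any given compact convex set, for
$h$ small). It is therefore symmetric. It is real, since $y\mapsto-y$
conjugates the integrand.

Point 1 comes from the hyperbolic beta integral (see
\cite[section 3.1]{KLV}): if $\re a_j>0$, $\re b_j>0$ and
$\sum_{j=1}^3(a_j+b_j)=Q$, then
\begin{equation} \label{eq:beta}
\int_\R\prod_{j=1}^3\gamma(a_j+iu)\gamma(b_j-iu)\,du
=\sqrt{\pi h}\prod_{j,k=1}^3\gamma(a_j+b_k)~.
\end{equation}
Write each $F_h(t'_j)$ with the shape $(2\pi/3,\pi/6,\pi/6)$, the first
angle being at the new edge. Let $\kappa$ be the sum of the three
variables $x$ at this edge, so that $\re\kappa=2Q$. The variable $s$
appears only in the factor $e^{-s(\kappa-2Q)/2h}$. By Fourier inversion,
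integrating in $s$ restricts the integral to $\kappa=2Q$, up to a factor
$4\pi h$. The three triples can then be written as
$$ (Q-a_j-b_j,\ a_j+iu,\ b_j-iu)~,\qquad \sum_j(a_j+b_j)=Q~, $$
with $\im a_1=0$, say. Their sums at the nine other edges do not depend on
$u$. They are the same as the sums obtained by giving $t_1$ and $t_2$ the
triples $(a_{j-1}+b_{j+1})_j$ and $(a_{j+1}+b_{j-1})_j$, with indices
modulo 3. These two triples, together with $u$, are affine coordinates on
the domain of integration. By (\ref{eq:beta}) and
$\gamma(x)\gamma(Q-x)=1$, the integral in $u$ of the nine gamma factors is
$\sqrt{\pi h}\prod_{j\neq k}\gamma(a_j+b_k)$. What remains is the integral
defining $F_h(t_1)F_h(t_2)$. So point 1 holds if $c_h$ is a suitable
multiple of $h^{-3/2}$.

\paragraph{2nd case: hyperideal simplices.}
Given $l\in\cL^6$, let $\tau_1,\dots,\tau_4$ be the half-perimeters of the
four faces. Let $\eta_1,\eta_2,\eta_3$ be the half-perimeters of the three
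cycles of four edges, and let $\eta_4=0$. Set
$m_h(s)=\sinh(s)\sinh(\pi s/h)$ and
$$ F_h(l)=c_h\prod_{j,k=1}^4\gamma\Big(\frac Q2+i\eta_k-i\tau_j\Big)^{-1/2}
\int_\R\prod_{j=1}^4\gamma(\zeta-i\tau_j)\,
\gamma\Big(\frac Q2-\zeta+i\eta_j\Big)\,dy~,\qquad\zeta=\alpha+iy~. $$
Here $\alpha\in(0,\pi/2)$ is arbitrary. The square roots have modulus one;
they are chosen continuous, and equal to $1$ at $l=0$. Up to
normalization, this is the $6j$-symbol of Ponsot and Teschner, for
$b^2=h/\pi$, in the symmetric form given by Teschner and Vartanov. It has
the form (\ref{eq:form}), with $U(y,l)=W(\alpha+iy,l)$, where
$$ W(\zeta,l)=\sum_{j=1}^4\Big(\Lambda(\zeta-i\tau_j)
+\Lambda\Big(\frac\pi2-\zeta+i\eta_j\Big)\Big)~. $$
We use two known results.
\begin{itemize}
\item For a suitable real $c_h$, equal to a constant times a power of $h$,
the function $F_h$ is real and satisfies point 1, which is its pentagon
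identity \cite{PT,TV}; see also \cite{LMSWY}.
\item For $l\in\Omega$, the function $W(\cdot,l)$ has a unique critical
point $\zeta(l)$ in the strip $0<\re\zeta<\pi/2$, and
$\re W(\zeta(l),l)=\cov(l)$. This is the volume formula of Murakami and
Ushijima \cite{MU}, in the form used in \cite{LMSWY}.
\end{itemize}
Given a shape $\theta$, let $l^0$ be its length vector, write
$\zeta(l^0)=\alpha+iy^0$, and use this value of $\alpha$. The eight
arguments of $\Lambda$ have real part in $(0,\pi/2)$. So, by
(\ref{eq:Lambda}), $\re U$ satisfies (ii), it is convex in $(y,l)$, and
its second derivative in $y$ is positive. In particular $\zeta(l)$ is a
non-degenerate critical point, and depends smoothly on $l$.
Differentiating $\re W(\zeta(l),l)=\cov(l)$ shows that the gradient of
$\re U$ at $(y^0,l^0)$ is $(0,\theta/2)$. By convexity,
$$ \re U(y,l)\geq\cov(l^0)+\frac12\theta\cdot(l-l^0)
=V(\theta)+\frac12\theta\cdot l~. $$
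This is (i), and (iii) follows from the strict convexity in $y$.
Proposition \ref{pr:weights} is proved.

\section{An integral which depends only on the boundary}

In this section we put together the weights of the simplices of a ball,
and we apply the results of section 2.

\begin{df}
Let $T$ be a ball, let $I$ be the set of its interior edges, and let $l$
be a function from its boundary edges to $\cL$. We set
$$ Z_T(l)=\int_{\cL^I}\prod_tF_h\big((l,\lambda)_{|t}\big)
\prod_{e\in I}m_h(\lambda_e)\,d\lambda~. $$
\end{df}

\begin{lemma} \label{lm:decay}
Let $\theta$ be an angle structure on $T$. For $h$ small enough, $Z_T(l)$
converges absolutely for all $l$, and
$$ \limsup_{h\to0}h\log|Z_T(l)|\leq-H(\theta,l)~. $$
If $\theta$ is geometric, with boundary lengths $l$, then
$h\log|Z_T(l)|\to-H(\theta,l)$.
\end{lemma}

\begin{proof}
Fix $\lambda^0\in\cL^I$. For any family $\vartheta=(\vartheta_t)$ of
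shapes, let
$$ E(\vartheta)=\sum_t\Big(V(\vartheta_t)+\frac12\vartheta_t\cdot
(l,\lambda^0)_{|t}\Big)-\pi\sum_{e\in I}\lambda^0_e~, $$
so that $E(\theta)=H(\theta,l)$. Let $\delta>0$ be small. By lemma
\ref{lm:trivial}, for each $\sigma\in\{\pm1\}^I$ there is a family of
shapes $\theta^\sigma=\theta+O(\delta)$ with angle sum
$2\pi+\delta\sigma_e$ at each $e\in I$. Given $\lambda$, take $\sigma_e$
to be the sign of $\lambda_e-\lambda^0_e$, and apply point 2 of
proposition \ref{pr:weights} with the shapes $\theta^\sigma$. The modulus
of the integrand is at most
\begin{equation} \label{eq:bound}
h^{-C}\exp\Big(-\frac1h\min_\sigma E(\theta^\sigma)
-\frac{\delta}{2h}|\lambda-\lambda^0|+C|\lambda|+C|l|\Big)~,
\end{equation}
with $C$ independent of $l$, $\lambda$ and $\delta$. This is integrable
when $h<\delta/2C$. Since $E(\theta^\sigma)=H(\theta,l)+O(\delta)$ and
$\delta$ is arbitrarily small, the upper bound follows.

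Suppose now that $\theta$ is geometric, with lengths $(l,\lambda^0)$.
Choose $r>0$ such that all the length vectors $(l,\lambda)_{|t}$ are in
$\Omega$ when $\lambda$ is in $B=\{|\lambda-\lambda^0|\leq r\}$. By point
3 of proposition \ref{pr:weights}, the modulus of the integrand on $B$ is
$\exp(-(\Phi(l,\lambda)+o(1))/h)$, with $\Phi$ as in (\ref{eq:Phi}). The
integrand is real and continuous, so it has constant sign on $B$ for $h$
small. Since $\Phi(l,\lambda^0)=H(\theta,l)$, the modulus of the integral
over $B$ is at least $\exp(-(H(\theta,l)+o(1))/h)$.

By (\ref{eq:schlafli}), $\theta$ is now a critical point of $E$, so that
$E(\theta^\sigma)=H(\theta,l)+O(\delta^2)$. Fix $\delta$ so small that
this error is less than $\delta r/8$. By (\ref{eq:bound}), the integral
over the complement of $B$ is $O(\exp(-(H(\theta,l)+\delta r/4)/h))$,
which is negligible.
\end{proof}

\begin{prop} \label{pr:invariance}
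Let $T$ and $T'$ be balls with the same boundary, each having an angle
structure. Then $Z_T=Z_{T'}$ for all small enough $h$.
\end{prop}

\begin{proof}
Only finitely many balls occur in the argument, and all of them have angle
structures. So we can take $h$ small enough for all the integrals to
converge absolutely, and use Fubini's theorem freely.

Let $S$ be a simplicial 2-sphere. By lemma \ref{lm:cones} and point 1 of
proposition \ref{pr:weights}, $Z_{C_v(S)}=Z_{C_w(S)}$ whenever $vw$ is an
edge of $S$. Since $S$ is connected, $Z_{C_v(S)}$ does not depend on $v$.
We call it $Z_S$.

We prove that $Z_T=Z_{\partial T}$, by induction on the number of interior
triangles. If there is none, $T$ is a simplex and is its own cone.
Otherwise, let $S=\partial T$, and cut $T$ along a triangle $vwx$ given by
lemma \ref{lm:cut}, with $xv$ and $xw$ on the boundary.

Suppose that $vw$ is on the boundary. Then $Z_T=Z_{T_1}Z_{T_2}$. The cone
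$C_v(S)$ is obtained by gluing $C_v(\partial T_1)$ and $C_v(\partial T_2)$
along $vwx$, so we also have $Z_S=Z_{\partial T_1}Z_{\partial T_2}$. The
induction hypothesis gives $Z_T=Z_S$.

Suppose that $vw$ is interior, and let $S^\circ=\partial T^\circ$. Given
$l$ on the edges of $S$, and $s\in\cL$, let $l^s$ be the function on the
edges of $S^\circ$ which is equal to $s$ on $vw$ and is the pull-back of
$l$ elsewhere. Then
$$ Z_T(l)=\int_\cL Z_{T^\circ}(l^s)\,m_h(s)\,ds~. $$
The two new triangles of $S^\circ$ contain $v$. So the map identifying
$x_1$ and $x_2$ induces a bijection from the 3-simplices of $C_v(S^\circ)$
to those of $C_v(S)$. The vertices $x_1$, $x_2$ and $w$ are adjacent to
$v$ in $S^\circ$. In $S$, the vertex $x$ is adjacent to $v$, but $w$ is
not, because $T$ is simplicial. The interior edges of $C_v(S)$ are
therefore those of $C_v(S^\circ)$, together with $vw$. Hence
$$ Z_S(l)=\int_\cL Z_{S^\circ}(l^s)\,m_h(s)\,ds~, $$
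and the induction hypothesis again gives $Z_T=Z_S$.
\end{proof}

\section{Edge lengths and dihedral angles}

We can now prove the four theorems, starting with the volume inequality.

\begin{proof}[Proof of theorem D]
Let $T$ and $T'$ be decompositions of $P$ and $P'$. Let $\theta,\theta'$
be their geometric angle structures, and $l,l'$ their boundary lengths.
Let $\tilde l$ be close to $l$, and let $\vartheta$ be any angle structure
on $T'$. By proposition \ref{pr:invariance},
$Z_T(\tilde l)=Z_{T'}(\tilde l)$ for $h$ small. Apply the second part of
lemma \ref{lm:decay} to $T$, with the structure $\theta(\tilde l)$ of
lemma \ref{lm:local}, and the first part to $T'$. We get
\begin{equation} \label{eq:main}
H(\vartheta,\tilde l)\leq H(\theta(\tilde l),\tilde l)~.
\end{equation}
For $\vartheta=\theta'$ and $\tilde l=l$, this is the inequality of the
theorem.

Suppose that it is an equality. First keep $\vartheta=\theta'$ in
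(\ref{eq:main}). The two sides have the same gradient at $\tilde l=l$, so
lemma \ref{lm:local} gives $\theta'_e=\theta_e$ for all boundary edges.

Next keep $\tilde l=l$. Then $\theta'$ maximizes $H(\cdot,l)$ among the
angle structures on $T'$. Introduce a Lagrange multiplier $\lambda_e/2$
for the angle sum at each interior edge of $T'$. By (\ref{eq:schlafli}),
the difference between $(l,\lambda)$ and the edge lengths of $T'$ is
orthogonal, on each simplex, to all variations of the shape. By lemma
\ref{lm:trivial}, it is trivial. So $l'=l$, after a change of the
horospheres of $P'$ in the ideal case.

Corresponding faces of $P$ and $P'$ are thus congruent, together with
their horospheres in the ideal case. Choose an isometry which sends one
face of $P$ to the corresponding face of $P'$, and its inner side to the
inner side. Since the dihedral angles agree, this isometry does the same
for the adjacent faces, and so for all faces.
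\end{proof}

\begin{proof}[Proof of theorems B and C]
Add the inequality of theorem D to the one obtained by exchanging $P$ and
$P'$. This gives
$$ \sum_e\big(l_e(P)-l_e(P')\big)\big(\theta_e(P)-\theta_e(P')\big)\geq0~, $$
with equality only if $P$ and $P'$ are congruent. The sum vanishes if the
lengths agree, and also if the angles agree.
\end{proof}

\begin{proof}[Proof of theorem A]
Translate the two spheres so that they are centered at $0$. Let $R$ be the
radius of the first, and consider the ball it bounds as the projective
model of $H^3$. Then $P$ is a decomposable ideal polyhedron. To a vertex
$p$ we associate the null vector $\hat p=(R,p)$ of Minkowski space, and
the horosphere $\{\langle\cdot,\hat p\rangle=-1\}$ of the hyperboloid
model. For any two vertices $p$ and $q$, adjacent or not, the signed
distance between their horospheres is
\begin{equation} \label{eq:chord}
\log\Big(-\frac{\langle\hat p,\hat q\rangle}{2}\Big)=2\log\frac{\|p-q\|}{2}~,
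\end{equation}
which does not involve $R$. Do the same for $P'$. The two ideal polyhedra
have the same edge lengths, so by theorem B an isometry of $H^3$ sends one
to the other. It sends horospheres to horospheres, because the three edge
lengths of a face determine the horospheres at its vertices. By
(\ref{eq:chord}), all the Euclidean distances between vertices are the
same in $P$ and in $P'$. So $P$ and $P'$ are congruent.
\end{proof}

\end{document}
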